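\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\Fix}{Fix}
\newcommand{\N}{\mathbb N}

\title[Property $(T)$ for higher Brin--Thompson groups]{A short proof that all higher Brin--Thompson groups are Kazhdan}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sauer and Schesler showed that the Brin--Thompson group $nV$ has property~$(T)$ once $n$ is large enough. We give a short proof of their theorem, which works for every $n\geq2$. In particular, $2V$ has property~$(T)$, which answers a question of theirs.
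\end{abstract}
\maketitle

\section{Introduction}

A discrete group has Kazhdan's property~$(T)$ if each of its unitary representations with almost invariant vectors has a non-zero invariant vector \cite{BHV}. Thompson's group $V$ is far from having this property, since Farley \cite{Farley} showed that it acts properly by isometries on a Hilbert space. For Brin's higher-dimensional versions $nV$ of $V=1V$ \cite{Brin04}, neither property~$(T)$ nor the Haagerup property had been decided until recently, see \cite{FWZ}.

The method that changed this was developed for $\Aut(F_n)$. Kaluba, Kielak and Nowak \cite{KKN} treated all large ranks at once by sorting the terms of the squared Laplacian according to the number of indices that two generators share. Nitsche \cite{Nitsche} removed the computer from the proof in high rank by passing to a limit as $n\to\infty$. Sauer and Schesler \cite{SS} extended his approach to a general criterion and deduced their main result, that $nV$ has property~$(T)$ for all sufficiently large $n$ \cite[Theorem~1.1]{SS}. Their proof, the only one we know of, gives no explicit value of $n$, and they ask about $2V$ \cite[Question~1.3]{SS}. We give a simpler proof, which covers every dimension not excluded by Farley's theorem.

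\begin{theorem}\label{thm:main}
The group $nV$ has property~$(T)$ for every $n\geq2$.
\end{theorem}

We also argue by contradiction and pass to a limit, but we keep $n$ fixed. The Cantor cube on which $nV$ acts is a disjoint union of $N$ copies of itself, which we call sheets, and we let $N$ tend to infinity. As generators we use the involutions that cut one sheet in half and exchange the halves with two other sheets. If property~$(T)$ fails, the limit produces a non-zero cocycle. Projecting it to the vectors that belong to the first sheet gives one vector $u_k$ for each cutting direction $k$, and these vectors are not all zero. They satisfy
\[
  D_ku_l=D_lu_k\qquad\text{and}\qquad\sum_{k=1}^nD_k^*u_k=0,
\]
where the $D_k$ are injective operators with $D_k^*D_l=D_lD_k^*$ for $k\neq l$. Expanding the squared norm of the sum shows that this is impossible when $n\geq2$.

The limiting argument in Section~\ref{sec:limit} is adapted from \cite[Lemma~2]{Nitsche} and \cite[Lemma~3.4]{SS}. Its first step is the usual spectral construction of almost harmonic cocycles, compare \cite{Ozawa}. Lemma~\ref{lem:projections} is the analogue of a familiar fact about representations of infinite symmetric and oligomorphic groups \cite{Olshanski,Tsankov,BJJ}, and weak limits along escaping indices are also central to \cite{SS}. The isometries from which we build $D_k$ are modelled on the link between Thompson's groups and Cuntz algebras \cite{Birget,Nekrashevych}. The final computation is the standard one for the Koszul complex of doubly commuting operators, compare \cite{Curto}. What is new is the limit in the number of sheets and the reduction to the two equations above.

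This reduction replaces the longest part of the proof in \cite{SS}, where weak limits of generators are shown to be commuting affine projections. We therefore need neither the absorption property nor the local conjugacy condition of that paper, nor the classification of involutions used to verify them. The only fact about $nV$ that we quote is that transpositions generate it. On the other hand, our argument is specific to $nV$. It does not reprove the general criterion of \cite{SS}, which also applies to $\Aut(F_n)$ and $\EL_n(R)$.

We mention one consequence. Building on several recent preprints, Fournier-Facio shows that if $nV$ has property~$(T)$, then $nV$ is not hyperlinear and $(n+1)V$ is not MF \cite[Corollary~A.5 and Theorem~A.10]{SS}. Together with Theorem~\ref{thm:main}, his results imply that $2V$ is neither hyperlinear nor sofic, and that $3V$ is not MF.

\section{Sheets and generators}\label{sec:generators}

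Fix $n\geq2$ and let $X=(\{0,1\}^{\N})^n$, where $\N=\{1,2,\dots\}$. An \emph{address} is an $n$-tuple of finite binary words. For addresses $v,w$ and $x\in X$, the products $vw$ and $wx$ are formed by concatenating in each coordinate. We write $0_k$ and $1_k$ for the addresses whose $k$-th word is $0$, respectively $1$, and whose other words are empty. Thus $X=0_kX\sqcup1_kX$ for $1\leq k\leq n$.

The \emph{sheets} of $X\times\N$ are the sets $X_i=X\times\{i\}$, and we put $X_I=X\times I$ for $I\subset\N$. In subscripts we abbreviate $\{1,2,3\}$ to $123$, and so on. A \emph{brick} is a set of the form $wX\times\{i\}$, and the \emph{canonical map} between two bricks is $(vx,i)\mapsto(wx,j)$. For disjoint bricks $B$ and $B'$, the \emph{transposition} $(B\ B')$ exchanges them canonically and fixes all other points.

\begin{definition}
For finite $I\subset\N$, let $G(I)$ be the group of homeomorphisms of $X\times\N$ that are the identity outside $X_I$ and are canonical on each piece of some finite partition of $X_I$ into bricks. Put
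\[
  G_N=G(\{1,\dots,N\})\qquad\text{and}\qquad G=\bigcup_NG_N.
\]
The \emph{Brin--Thompson group} $nV$ is $G_1$.
\end{definition}

Cut $X_1$ into $|I|$ bricks and map them canonically onto the sheets of $X_I$. Conjugation by this map gives an isomorphism
\begin{equation}\label{eq:iso}
  nV\cong G(I)\qquad\text{for every finite non-empty }I\subset\N.
\end{equation}
Brin proved that $nV$ is generated by transpositions \cite[Theorem~1]{Brin10}. The same then holds for $G(I)$, because \eqref{eq:iso} takes each transposition to a product of transpositions, as one sees by subdividing its two bricks finely enough.

By permuting sheets, we regard the group $\Sigma$ of finitely supported permutations of $\N$ as a subgroup of $G$. We put $\Sigma_N=\Sigma\cap G_N$.

\begin{definition}
For $1\leq k\leq n$ and distinct $i,j,m\in\N$, let $s^k_{ijm}\in G(\{i,j,m\})$ be the involution
\[
  (0_kx,i)\longleftrightarrow(x,j),\qquad(1_kx,i)\longleftrightarrow(x,m)\qquad(x\in X).
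\]
For finite $I\subset\N$, let $S_I$ be the set of all $s^k_{ijm}$ with $i,j,m\in I$.
\end{definition}

Conjugation by an element of $\Sigma$ applies that permutation to the lower indices.

\begin{lemma}\label{lem:generation}
If $|I|\geq4$, then $S_I$ generates $G(I)$.
\end{lemma}
\begin{proof}
We first show that $(B\ X_r)\in\langle S_I\rangle$ whenever $B=wX\times\{i\}$ and $i,r\in I$ are distinct. We use induction on the number of letters in $w$. Choose distinct $j,m\in I\setminus\{i,r\}$. If $w$ has no letters, then $(B\ X_r)=s^1_{ijm}s^1_{rjm}s^1_{ijm}$. Otherwise $w=0_kv$ or $w=1_kv$ for some $k$ and $v$. Put $C=vX\times\{j\}$ in the first case and $C=vX\times\{m\}$ in the second. Then $s^k_{ijm}$ conjugates $(C\ X_r)$ to $(B\ X_r)$, which completes the induction.

For disjoint bricks $B,B'\subset X_I$, choose $r\in I$ such that $X_r$ meets neither. Then $(B\ B')=(B\ X_r)(B'\ X_r)(B\ X_r)$ lies in $\langle S_I\rangle$.
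\end{proof}

We need two relations. The second is a form of the relation in \cite{Brin05} which says that cuts in two different directions can be made in either order.

\begin{lemma}\label{lem:relations}
Let $\sigma=(2,4)(3,5)\in\Sigma$.
\begin{enumerate}[label=(\roman*)]
\item For every $k$, we have $s^k_{123}\,s^k_{145}=\sigma\,s^k_{123}$.
\item For $k\neq l$, the elements $g=s^k_{123}\,s^l_{245}\,s^l_{367}$ and $h=s^l_{123}\,s^k_{246}\,s^k_{357}$ satisfy $hg^{-1}\in G(\{2,\dots,7\})$.
\end{enumerate}
\end{lemma}
\begin{proof}
The conjugate of $s^k_{145}$ by $s^k_{123}$ exchanges $(x,2)$ with $(x,4)$ and $(x,3)$ with $(x,5)$, and fixes everything else. This is (i). For (ii), both $g$ and $h$ send $(x,4)$, $(x,5)$, $(x,6)$, $(x,7)$ to
\[
  (0_k0_lx,1),\qquad(0_k1_lx,1),\qquad(1_k0_lx,1),\qquad(1_k1_lx,1),
\]
respectively, because letters in different coordinates commute. These points exhaust $X_1$, so $hg^{-1}\in G_7$ is the identity on $X_1$.
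\end{proof}

\section{A limiting cocycle}\label{sec:limit}

A \emph{cocycle} for an orthogonal representation of a group on a real Hilbert space is a map $b$ from the group to that space with $b(gh)=b(g)+gb(h)$. Our cocycles will vanish on permutations of sheets. For an involution $s$ and a permutation $\rho$, they therefore satisfy
\begin{equation}\label{eq:symmetry}
  sb(s)=-b(s)\qquad\text{and}\qquad b(\rho g\rho^{-1})=\rho b(g).
\end{equation}

\begin{proposition}\label{prop:limit}
Suppose that $nV$ does not have property~$(T)$. Then $G$ has an orthogonal representation on a real Hilbert space $H$ without non-zero invariant vectors, and a non-zero cocycle $b\colon G\to H$ vanishing on $\Sigma$, such that the following hold.
\begin{enumerate}[label=(\roman*)]
\item If $g\in G(I)$ and $h\in G(J)$ with $I$ and $J$ disjoint, then $gb(h)=b(h)$.
\item The vectors $q_I=\sum_{s\in S_I}b(s)$ satisfy $\langle q_{123},q_{145}\rangle\leq0$.
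\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: Almost harmonic cocycles.}
Let $N\geq6$ and $S=S_{\{1,\dots,N\}}$. By \eqref{eq:iso}, the group $G_N$ has a unitary representation on a space $H^N$ with almost invariant vectors and no non-zero invariant vector. The self-adjoint operator $\Delta=\sum_{s\in S}(1-s)$ satisfies
\[
  \langle\Delta\xi,\xi\rangle=\frac12\sum_{s\in S}\|s\xi-\xi\|^2.
\]
It commutes with $\Sigma_N$, so it preserves the space $L$ of $\Sigma_N$-fixed vectors. An almost invariant unit vector is close to its average over the finite group $\Sigma_N$. Hence $0$ lies in the spectrum of $\Delta|_L$, and we can choose $\xi\neq0$ in the spectral subspace of $\Delta|_L$ for the interval $[0,1/|S|]$.

The cocycle $b_N(g)=g\xi-\xi$ vanishes on $\Sigma_N$. Since $\xi$ is not invariant and $S$ generates $G_N$, we can scale $\xi$ so that $\max_{s\in S}\|b_N(s)\|=1$. By \eqref{eq:symmetry}, this maximum is attained in $S_{123}$. Moreover,
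\begin{equation}\label{eq:harmonic}
  \Bigl\|\sum_{s\in S}b_N(s)\Bigr\|^2=\|\Delta\xi\|^2\leq\frac{\langle\Delta\xi,\xi\rangle}{|S|}\leq1.
\end{equation}
From now on we view $H^N$ as a real Hilbert space.

\smallskip
\emph{Step 2: Counting.}
For a three-element set $I\subset\{1,\dots,N\}$, put $q^N_I=\sum_{s\in S_I}b_N(s)$, so that $\|q^N_I\|\leq6n$. By \eqref{eq:symmetry}, the number $\langle q^N_I,q^N_J\rangle$ depends only on $N$ and $r=|I\cap J|$. We denote it by $a_r(N)$ and note that it is bounded in $N$. The sets $S_I$ with $|I|=3$ partition $S$. Pairing the sum in \eqref{eq:harmonic} with $q^N_{123}$ therefore gives
\begin{equation}\label{eq:count}
  \Bigl|\binom{N-3}{3}a_0(N)+3\binom{N-3}{2}a_1(N)+3(N-3)a_2(N)+a_3(N)\Bigr|\leq6n.
\end{equation}
In particular, $a_0(N)\to0$. If $s$ and $t$ are commuting involutions, then $\frac14(1-s)(1-t)$ is an orthogonal projection, so
\[
  \langle b_N(s),b_N(t)\rangle=\langle\xi,(1-s)(1-t)\xi\rangle=\tfrac14\|(1-s)(1-t)\xi\|^2.
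\]
Consequently,
\begin{equation}\label{eq:disjoint}
  a_0(N)=\frac14\sum_{s\in S_{123}}\sum_{t\in S_{456}}\|sb_N(t)-b_N(t)\|^2\geq0,
\end{equation}
and now \eqref{eq:count} also gives $\limsup_Na_1(N)\leq0$.

\smallskip
\emph{Step 3: The limit.}
Let $H$ be the ultraproduct of the Hilbert spaces $H^N$ along a non-principal ultrafilter. Every $g\in G$ lies in $G_N$ for all large $N$, so $G$ acts orthogonally on $H$. If $g$ is a product of $c$ of the generators $s^k_{ijm}$, then $\|b_N(g)\|\leq c$ for all large $N$. Thus $b(g)=[b_N(g)]_N$ defines a cocycle. It vanishes on $\Sigma$, and it is non-zero because $\max_{s\in S_{123}}\|b(s)\|=1$. The estimate for $a_1(N)$ gives (ii).

To prove (i), enlarge $I$ and $J$ to disjoint sets with at least four elements each. By \eqref{eq:symmetry}, \eqref{eq:disjoint} and $a_0(N)\to0$, we have $sb(t)=b(t)$ for all $s\in S_I$ and $t\in S_J$. By Lemma~\ref{lem:generation}, the space of $G(I)$-fixed vectors thus contains $b(S_J)$. This space is $G(J)$-invariant, since $G(I)$ and $G(J)$ commute. By the cocycle identity it contains $b(G(J))$.

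Finally, $sb(s)=-b(s)$ shows that $b(s)$ is orthogonal to the $G$-invariant vectors for every generator $s$. Hence $b$ takes values in the orthogonal complement of these vectors, and we replace $H$ by that complement.
\end{proof}

\section{The geometry of a single sheet}\label{sec:sheet}

Throughout this section, $H$ and $b$ are as in Proposition~\ref{prop:limit}. For a compact open set $U\subset X\times\N$, let $\Fix(U)$ be its pointwise stabilizer in $G$. Let $H_U$ be the space of vectors fixed by $\Fix(U)$, and let $P_U$ be the orthogonal projection onto $H_U$. The spaces $H_U$ increase with $U$, and $H_\varnothing=0$. We also have
\begin{equation}\label{eq:equivariance}
  gP_U=P_{gU}\,g\quad\text{for }g\in G,\qquad P_U\,g=P_U\quad\text{for }g\in\Fix(U).
\end{equation}

\begin{lemma}\label{lem:projections}
For compact open sets $U$ and $U'$, we have $P_{U'}P_U=P_{U\cap U'}$.
\end{lemma}
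\begin{proof}
Let $y\in H_U$. For large $r$, let $g_r\in\Fix(U')$ be the involution that exchanges $(x,i)$ with $(x,i+r)$ for all $(x,i)\in U\setminus U'$. Let $z$ be a weak limit of a subsequence of $(g_ry)_r$. Any $h\in\Fix(U\cap U')$ is the identity on all but finitely many sheets. For large $r$ it therefore lies in $\Fix(g_rU)$ and fixes $g_ry$. Hence $z\in H_{U\cap U'}\subset H_{U'}$. By \eqref{eq:equivariance},
\[
  P_{U'}y=P_{U'}z=z=P_{U\cap U'}z=P_{U\cap U'}y.
\]
Thus $P_{U'}P_U=P_{U\cap U'}P_U=P_{U\cap U'}$.
\end{proof}

We write $H_I$ and $P_I$ when $U=X_I$. In this notation, Proposition~\ref{prop:limit}(i) says that
\begin{equation}\label{eq:support}
  b(G(I))\subset H_I.
\end{equation}

For an address $w$, choose $g\in G$ with $g(x,1)=(wx,1)$ for all $x\in X$. For example, take $g=(B\ X_2)(X_1\ X_2)$ with $B=wX\times\{1\}$. The restriction $T_w$ of $g$ to $H_1$ does not depend on this choice, since two choices differ by an element of $\Fix(X_1)$ on the right. It is an isometry of $H_1$ onto $H_{wX\times\{1\}}\subset H_1$, and $T_vT_w=T_{vw}$. We regard $T_w$ as an operator on $H_1$ and take adjoints there.

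\begin{definition}
For $1\leq k\leq n$, put
\[
  A_k=T_{0_k}+T_{1_k},\qquad D_k=1-A_k,\qquad u_k=P_1b(s^k_{123})\in H_1.
\]
\end{definition}

\begin{lemma}\label{lem:operators}
Each $D_k$ is injective, and $D_k^*D_l=D_lD_k^*$ for $k\neq l$.
\end{lemma}
\begin{proof}
The halves $0_kX$ and $1_kX$ are disjoint, so $T_{0_k}$ and $T_{1_k}$ have orthogonal images by Lemma~\ref{lem:projections}. Hence $\|A_ky\|=\sqrt2\,\|y\|$ for $y\in H_1$, and $A_ky=y$ forces $y=0$.

Let $k\neq l$, $v\in\{0_k,1_k\}$ and $w\in\{0_l,1_l\}$. Then $vw=wv$ and $vX\cap wX=vwX$. Since $T_vT_v^*$ is the projection of $H_1$ onto $H_{vX\times\{1\}}$, and likewise for $w$ and $vw$, Lemma~\ref{lem:projections} gives
\[
  T_vT_v^*\,T_wT_w^*=T_{vw}T_{wv}^*=T_vT_wT_v^*T_w^*.
\]
Multiplying by $T_v^*$ on the left and by $T_w$ on the right yields $T_v^*T_w=T_wT_v^*$. Summing over $v$ and $w$, we get $A_k^*A_l=A_lA_k^*$, and the claim follows.
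\end{proof}

It remains to translate Lemma~\ref{lem:relations} and Proposition~\ref{prop:limit}(ii) into statements about the vectors $u_k$.

\begin{proposition}\label{prop:equations}
The vectors $u_1,\dots,u_n$ have the following properties.
\begin{enumerate}[label=(\roman*)]
\item They are not all zero.
\item $\sum_kD_k^*u_k=0$.
\item $D_lu_k=D_ku_l$ for $k\neq l$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\sigma=(2,4)(3,5)$. If $y\in H_{123}$, then $\sigma y\in H_{145}$ and $P_1\sigma y=P_1y$. So Lemma~\ref{lem:projections} gives
\begin{equation}\label{eq:overlap}
  \langle y,\sigma y\rangle=\|P_1y\|^2\qquad\text{for }y\in H_{123}.
\end{equation}
For a given $k$, we abbreviate $s=s^k_{123}$.

\smallskip
(i) Put $s'=s^k_{145}$, so that $b(s')=\sigma b(s)$. By \eqref{eq:symmetry} and Lemma~\ref{lem:relations}(i),
\[
  s\bigl(b(s')-b(s)\bigr)=b(ss')=b(\sigma s)=\sigma b(s).
\]
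Thus the triangle with vertices $0$, $b(s)$ and $\sigma b(s)$ is equilateral. By \eqref{eq:overlap},
\[
  \|u_k\|^2=\langle b(s),\sigma b(s)\rangle=\tfrac12\|b(s)\|^2.
\]
If all $u_k$ were zero, then $b$ would vanish on every $s^k_{123}$. By \eqref{eq:symmetry} and Lemma~\ref{lem:generation}, it would vanish on $G$, which it does not.

\smallskip
(ii) By \eqref{eq:overlap} and Proposition~\ref{prop:limit}(ii), we have $\|P_1q_{123}\|^2=\langle q_{123},q_{145}\rangle\leq0$. So $q_{123}$ is orthogonal to $H_1$.

Let $y\in H_1$. For $\rho\in\Sigma$, the vector $\rho y$ depends only on $i=\rho(1)$, and we denote it by $y^{(i)}$. The definitions of $s$ and $T_w$ give
\begin{equation}\label{eq:A}
  s\bigl(y^{(2)}+y^{(3)}\bigr)=A_ky.
\end{equation}
Together with \eqref{eq:symmetry}, this yields
\begin{align*}
  \sum_{\rho\in\Sigma_3}\langle b(\rho^{-1}s\rho),y\rangle
  &=2\langle b(s),y+y^{(2)}+y^{(3)}\rangle\\
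  &=2\langle b(s),y-A_ky\rangle=2\langle u_k,D_ky\rangle.
\end{align*}
Summing over $k$, we obtain $0=\langle q_{123},y\rangle=2\langle\sum_kD_k^*u_k,y\rangle$ for all $y\in H_1$.

\smallskip
(iii) Let $g$ and $h$ be as in Lemma~\ref{lem:relations}(ii), and put $f=hg^{-1}$. Since $f\in G(\{2,\dots,7\})$, we have $P_1f=P_1$, while $P_1b(f)=0$ by \eqref{eq:support} and Lemma~\ref{lem:projections}. From $b(h)=b(f)+fb(g)$ we get $P_1b(h)=P_1b(g)$.

We compute both sides. By the cocycle identity and Proposition~\ref{prop:limit}(i),
\[
  b(g)=b(s)+s\bigl(b(s^l_{245})+b(s^l_{367})\bigr).
\]
As $sX_{23}=X_1$, we have $P_1s=sP_{23}$. Choose $\rho\in\Sigma$ sending $1,2,3$ to $2,4,5$. Then \eqref{eq:support}, Lemma~\ref{lem:projections} and \eqref{eq:equivariance} give
\[
  P_{23}b(s^l_{245})=P_2b(s^l_{245})=P_2\,\rho\,b(s^l_{123})=\rho u_l=u_l^{(2)}.
\]
In the same way $P_{23}b(s^l_{367})=u_l^{(3)}$. By \eqref{eq:A}, it follows that $P_1b(g)=u_k+A_ku_l$. Exchanging $k$ with $l$ and $5$ with $6$ in this computation gives $P_1b(h)=u_l+A_lu_k$. Hence $u_k-A_lu_k=u_l-A_ku_l$.
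\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $nV$ does not have property~$(T)$, so that Proposition~\ref{prop:limit} and the results of this section apply. For $k\neq l$, Lemma~\ref{lem:operators} and Proposition~\ref{prop:equations}(iii) give
\[
  \langle D_k^*u_k,D_l^*u_l\rangle=\langle D_k^*D_lu_k,u_l\rangle=\langle D_lu_k,D_ku_l\rangle=\|D_lu_k\|^2.
\]
By Proposition~\ref{prop:equations}(ii),
\[
  0=\Bigl\|\sum_kD_k^*u_k\Bigr\|^2=\sum_k\|D_k^*u_k\|^2+\sum_{k\neq l}\|D_lu_k\|^2.
\]
Since $n\geq2$, for each $k$ there is some $l\neq k$, and then $D_lu_k=0$. As $D_l$ is injective, every $u_k$ is zero. This contradicts Proposition~\ref{prop:equations}(i).
\end{proof}

\end{document}
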